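\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsfonts,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{\bf{Remark}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ep}{\epsilon}
\newcommand{\Xr}{X_{\mathrm{reg}}}
\newcommand{\eu}{\mathrm{eu}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\val}{Val}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\nil}{Nil}
\DeclareMathOperator{\Sp}{Sp}

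\title{The Dixmier property for quantisations and deformations of
symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Dixmier's problem for conical symplectic singularities. We
show that if such a singularity has finitely many graded Poisson
automorphisms then every injective endomorphism of any of its filtered
quantisations or filtered Poisson deformations is an automorphism, and
that there are only finitely many of these. This applies to the
spherical symplectic reflection algebras of all irreducible finite
subgroups of $\Sp(2n,\C)$, to central reductions of finite
$W$-algebras of distinguished nilpotent elements, and to quiver
varieties of trees. In particular an endomorphism of a Weyl algebra
which commutes with an irreducible finite group is linear. The proof
rests on an inequality for the pole order of the Poisson bracket along
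a valuation, which we obtain from a Monge--Amp\`ere equation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Dixmier asked whether every endomorphism of a Weyl
algebra is an automorphism, \cite{dix}. Following Alp\"oge's
counterexample to the Jacobian conjecture, see \cite{vde}, the answer
is known to be negative for the $n$th Weyl algebra when $n\geq 3$, and
the Poisson version of the question fails already for $\C^4$,
\cite{long}. An algebra, or a Poisson algebra, is said to have the
\textit{Dixmier property} if all its injective endomorphisms are
bijective, see \cite{hn} for example. The Weyl algebras belong to a
much larger class, the quantisations of conical symplectic
singularities, and the problem remains of finding which members of
this class have the Dixmier property.

Even the automorphisms of these algebras are poorly understood. For
Kleinian singularities of type $D$ they were found by Levy,
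\cite{levy}, and for the corresponding Poisson deformations by
Castellan, \cite{cas}: they are finite in number and preserve the
filtration. In type $A$ neither statement holds. On the Poisson side,
Huang, Tang, Wang and Zhang used valuations to establish the Dixmier
property for certain surfaces whose bracket has positive degree,
\cite{htwz}, whereas the bracket of a symplectic singularity has
negative degree. We settle the problem for all conical symplectic
singularities without continuous symmetries, in every dimension.

\subsection{}\label{main} Let $X=\spec R$ be a conical symplectic
singularity. Thus $R=\bigoplus_{i\geq 0}R_i$ with $R_0=\C$, and the
Poisson bracket has degree $-\ell<0$. A \textit{filtered quantisation}
of $R$ is an algebra $\A=\bigcup_{i\geq 0}\A_i$ such that
$[\A_i,\A_j]\subseteq\A_{i+j-\ell}$ and $\gr\A\cong R$ as graded
Poisson algebras. A \textit{filtered Poisson deformation} is a
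commutative Poisson algebra satisfying the same conditions, with its
bracket in place of the commutator; homomorphisms between these are
always taken to be Poisson. Let $G(X)$ be the algebraic group of
graded Poisson automorphisms of $R$. Every Poisson derivation of $R$
is Hamiltonian, \cite[\S 2.4]{es}, so $G(X)$ is finite if and only if
$R_\ell=0$.

\begin{thm}
Suppose that $G(X)$ is finite. Let $\A$ and $\A'$ be two filtered
quantisations, or two filtered Poisson deformations, of $R$. Then
every injective homomorphism $\A\to\A'$ is an isomorphism of filtered
algebras. In particular $\A$ has the Dixmier property. The group of
all automorphisms of $\A$ embeds in $G(X)$.
\end{thm}

\subsection{}\label{weyl} The theorem gives an equivariant form of
Dixmier's conjecture which is true in all ranks.

\begin{cor}
Let $V$ be a symplectic vector space and let $G<\Sp(V)$ be a finite
group with no nonzero invariant quadratic form; for instance, $G$
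could be any irreducible finite subgroup. Then every $G$-equivariant
endomorphism of the Weyl algebra of $V$, or of the Poisson algebra
$\C[V]$, is a linear automorphism.
\end{cor}

The hypothesis on $G$ is necessary as well as sufficient, see
\ref{quotients}.

\subsection{}\label{nilthm} For a homogeneous $H\in R$ of positive
degree let $\nil(H)$ be the subalgebra of elements killed by a power
of $\{H,-\}$. We call $H\neq 0$ \textit{generically nilpotent} if $R$
is algebraic over $\nil(H)$. An injective homomorphism which does not
respect the filtrations produces such an element, so Theorem
\ref{main} is a consequence of the first part of the following.

\begin{thm}\mbox{}
\begin{enumerate}
\item If $G(X)$ is finite then $R$ has no generically nilpotent
element. If $G(X)$ is infinite then $X$ has a nontrivial Hamiltonian
action of the additive group.
\item If $H$ is a generically nilpotent form on a symplectic vector
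space $V$ then the closure of the $\Sp(V)$-orbit of $H$ contains $0$.
\end{enumerate}
\end{thm}

\subsection{}\label{local} This in turn comes from a local statement.
Let $X$ be any affine variety of dimension $2n$ with symplectic
singularities and let $\m$ be the ideal of a point $o\in X$. For a
divisorial valuation $v$ centred at $o$ we write $A(v)$ for its log
discrepancy and $\lambda(v)$ for the order of the pole of the Poisson
bracket along $v$, see \ref{pole}. One always has $A(v)\leq
n\lambda(v)$, and we say that $v$ is \textit{symplectic} if equality
holds.

\begin{thm}
Let $\fb$ be an $\m$-primary ideal and let $\gamma>0$. If the
inequality $v(\fb)>\gamma\lambda(v)$ holds for some divisorial
valuation centred at $o$, then it holds for some symplectic Koll\'ar
component over $o$.
\end{thm}

The closest earlier work is the proof of Kaledin's conjecture by Xu
and Zhuang, \cite{xz}, which follows that of Namikawa and Odaka in the
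smoothable case, \cite{no}. Xu and Zhuang characterise the Koll\'ar
components along which the symplectic form stays nondegenerate, and
use K-stability to find such components near the minimiser of the
normalised volume. We need one which retains a property of an
arbitrary valuation, whose graded ring need not be finitely generated,
and our argument is different.

\subsection{} The main step towards Theorem \ref{local} is Theorem
\ref{compare}, which bounds the increase of $\lambda$ when a valuation
is replaced by a larger one. Its proof is analytic. It uses the
identity relating $df\wedge dg\wedge\sigma^{n-1}$ to $\{f,g\}$, where
$\sigma$ is the symplectic form, in a way reminiscent of the extension
criterion of Kebekus and Schnell, \cite{ks}. We then maximise a
suitable function over all Koll\'ar components, following the use of
bounded complements in \cite{xu}. If the maximiser were not
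symplectic then the leading term of the bracket would have symplectic
leaves of positive codimension, and we could improve the maximiser by
moving it towards one of these leaves.

\subsection{} Section \ref{valuations} contains the facts about
valuations that we require. In Section \ref{envelope} we construct a
plurisubharmonic function for which the length of the Poisson bivector
is controlled, and in Section \ref{comparison} we use it to compare
pole orders. Theorem \ref{local} is proved in Section \ref{kollar},
Theorem \ref{nilthm} in Section \ref{nilpotent} and Theorem \ref{main}
in Section \ref{endo}. Section \ref{examples} treats examples and
includes the proof of Corollary \ref{weyl}.

\section{Symplectic singularities and valuations}\label{valuations}

\subsection{Notation} All varieties are complex. Until the end of
Section \ref{kollar}, $X=\spec R$ is an affine variety of dimension
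$N=2n>0$ with symplectic singularities in the sense of \cite{beau}.
So $X$ is normal and its smooth locus, $\Xr$, carries a symplectic
form $\sigma$ which extends to any resolution. The singularities of
$X$ are canonical and $\sigma^n$ generates the canonical sheaf. We
denote the Poisson bivector by $\pi$ and the function field by $K$.

Fix $o\in X$ with ideal $\m$. Let $\val$ be the set of valuations
$c\cdot\ord_F$, where $c\in\Q_{>0}$ and $F$ is a prime divisor over
$X$ with centre $o$. We put $\fa_m(v)=\{f\in R: v(f)\geq m\}$, and we
write $v\leq v'$ if $v(f)\leq v'(f)$ for all $f\in R$. The log
canonical threshold at $o$ of a nonzero ideal $\fa\subseteq\m$ is the
positive number $\lct(\fa)=\inf_{v\in\val}A(v)/v(\fa)$.

\subsection{The pole order}\label{pole} For a divisorial valuation $v$
of $K$ define
\[
\lambda(v)=\max\{v(f)+v(g)-v(\{f,g\}) : f,g\in K^\times\}.
\]
Valuations satisfying a bound of this kind are the Poisson valuations
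of \cite{htwz}. Since $\{f,g\}/fg=\pi(d\log f,d\log g)$, it is enough
to let $f$ and $g$ range over a ring with fraction field $K$.

Let $z_1,\dots,z_N$ be coordinates at a general point of a divisor
$F=\{z_1=0\}$. Then $\lambda(\ord_F)$ is the order of the pole of
$\pi$ in the logarithmic frame
$z_1\partial_1,\partial_2,\dots,\partial_N$. In the same frame the
pole of $\pi^n$ has order $A(\ord_F)$. Therefore
\begin{equation}\label{Alambda}
0<A(v)\leq n\lambda(v)\quad\text{for all }v\in\val,
\end{equation}
with equality exactly when the leading term of $\pi$ is generically
nondegenerate.

Logarithmic tangent sheaves are unchanged by toroidal blow-ups and, at
the generic point of a divisor, by finite covers. This has two
consequences. First, if $v$ is monomial with rational weights with
respect to a normal crossing divisor, and $\pi_{ij}$ are the
coefficients of $\pi$ in a logarithmic frame for this divisor, then
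\begin{equation}\label{monomial}
\lambda(v)=\max_{i,j}\,(-v(\pi_{ij})).
\end{equation}
Second, $\lambda$ does not change when a divisorial valuation is
extended along a finite extension of Poisson fields.

\subsection{Koll\'ar components}\label{facts} A divisor $E$ over $o$
is a \textit{Koll\'ar component} if there is a projective birational
map $X'\to X$, an isomorphism away from $o$, with fibre $E$ over $o$,
such that $(X',E)$ is plt and $-E$ is $\Q$-Cartier and relatively
ample. We use the same name for the multiples of $\ord_E$ in $\val$.
The following results are known.

\begin{enumerate}
\item The log canonical threshold of an $\m$-primary ideal is computed
by a Koll\'ar component, \cite[Proposition 2.10]{lx}.
\item There is an integer $q$, depending only on $N$, such that for
each Koll\'ar component $v$ there exists $f\in\m$ with $\lct(f)=1/q$
and $v(f)=qA(v)$. This is \cite[Theorem 1.8]{bir}, in the form given
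in \cite[\S 2.4]{xu}.
\item If $\ord_F$ computes the log canonical threshold of an
$\m$-primary ideal, or is a Koll\'ar component, then
$\bigoplus_m\fa_m(\ord_F)$ is finitely generated; this follows from
\cite[Corollary 1.4.3]{bchm}. For a Koll\'ar component the ring
$\bigoplus_m\fa_m/\fa_{m+1}$ is a normal domain of dimension $N$,
\cite[\S 2.4]{lx}.
\item Let $v=\ord_F\in\val$. There exist $0\neq g_0\in\m$ and an
integer $e\geq 0$ such that $g_0^j\,\fa_{(m+e)j}(v)\subseteq
\fa_m(v)^j$ for all $m,j\geq 1$. See \cite{els} for smooth $X$ and
\cite[Theorem 3.6]{blum} in general.
\end{enumerate}

\subsection{}\label{alpha} A valuation which is larger than a Koll\'ar
component has a definitely larger log discrepancy.

\begin{lem}
Let $v=\ord_E$ be a Koll\'ar component. There exists $\alpha>0$ such
that, for all $v'\in\val$ with $v'\geq v$ and all $0\neq f\in\m$,
\[
A(v')\geq A(v)+\alpha\Big(\frac{v'(f)}{v(f)}-1\Big).
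\]
\end{lem}
\begin{proof}
Let $\Delta_E$ be the different on $E$. The pair $(E,\Delta_E)$ is
projective and klt, so its $\alpha$-invariant is positive. Thus we can
choose $0<\alpha\leq A(v)$ such that $(E,\Delta_E+\alpha D')$ is klt
for every effective $D'\sim_\Q -E|_E$. Write the divisor of $f$ on
$X'$ as $kE+D$, where $k=v(f)$. By inversion of adjunction
$(X',E+\frac{\alpha}{k}D)$ is log canonical near $E$, which gives
\[
A(v')-A(v)v'(E)\geq\frac{\alpha}{k}v'(D)
=\alpha\Big(\frac{v'(f)}{k}-v'(E)\Big).
\]
For divisible $m$ the ideal $\fa_m(v)$ generates
$\mathcal{O}_{X'}(-mE)$, so $v'(E)\geq 1$. The lemma follows.
\end{proof}

\section{A Monge--Amp\`ere envelope}\label{envelope}

\subsection{}\label{setup} Embed $X$ in an affine space with
coordinates $x_i$ so that $o$ is the origin, and let $\overline X$ be
its projective closure. Let $Y\to\overline X$ be a resolution,
obtained by blow-ups with centres away from $\Xr$, on which the ideal
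of the closure of $X\setminus\Xr$ becomes invertible. Let $L$ be the
pullback of the hyperplane bundle and put
\[
\rho=\log(1+|x|^2),\qquad \omega_0=dd^c\rho .
\]
We normalise $dd^c$ so that $\omega_0$, which is a smooth semipositive
form on $Y$, represents $c_1(L)$. We also fix a K\"ahler form
$\omega_Y$ induced by a projective embedding of $Y$.

Choose polynomials $g=(g_1,\dots,g_p)$ whose homogenisations in some
degree $k$ generate the ideal sheaf of the closure of
$X\setminus\Xr$, and let $\psi=\log|g|^2-k\rho$. On $Y$ we have
\[
k\omega_0+dd^c\psi=\Theta+[D],
\]
where $\Theta$ is smooth and semipositive and $D$ is an effective
divisor. The image of $D$ in $\overline X$ has codimension at least
two, so
\begin{equation}\label{null}
D\cdot L^{N-1}=0.
\end{equation}
The function $\psi-\rho$ has logarithmic poles along the whole of the
divisor $Y\setminus\Xr$.

\subsection{}\label{envprop} For a semipositive $(1,1)$-form $\omega$
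we write $|\pi|_\omega$ for the length of $\pi$ with respect to
$\omega$. The rest of this section proves the following.

\begin{prop}
There is a constant $b>0$, depending only on the choices in
\ref{setup}, with the following property. Let $\chi$ be a smooth
function on $Y$ which is constant outside a compact subset of $\Xr$.
Then there is a bounded $\omega_0$-plurisubharmonic function $h$ on
$Y$ such that $\omega=\omega_0+dd^ch$ has locally bounded coefficients
on $\Xr$, and such that:
\begin{enumerate}
\item $h'\leq h\leq\chi$ for every smooth $h'\leq\chi$ with
$\omega_0+dd^ch'\geq\frac12\omega_0$;
\item if $B\Subset\Xr$ is a coordinate ball on which $\rho+\chi\geq0$
and $\theta=\omega_0+dd^c\chi$ is positive with constant coefficients,
and if $h\leq\chi-1$ outside a compact subset of $B$, then
\[
|\pi|^2_\omega\leq N^2e^{b(\rho+h)}\sup_B\big(e^{b\rho}|\pi|^2_\theta\big)
\]
almost everywhere on $\Xr$.
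\end{enumerate}
\end{prop}

In this section $C$ denotes constants which may depend on $\chi$ and
on the number $\ep$ below.

\subsection{Construction}\label{construction} We use a variant of
Berman's approximation of envelopes, \cite{berman}. Fix
$0<\ep\leq2^{-N-1}$, to be chosen in \ref{bochner}. For $0<t\leq1$ let
$\omega_t=\omega_0+t\omega_Y$. By \cite[Theorem 4]{yau} there is a
smooth function $h_t$ such that $\tilde\omega=\omega_t+dd^ch_t$ is
K\"ahler and
\[
\tilde\omega^N=\big(\ep+e^{(h_t-\chi)/t}\big)\,\omega_t^N .
\]
At a maximum of $h_t-\chi$ we have
$\tilde\omega\leq\omega_t+dd^c\chi\leq C\omega_t$. If $h'$ is as in
(1) then at a minimum of $h_t-h'$ we have
$\tilde\omega\geq\frac12\omega_t$, so that $e^{(h_t-\chi)/t}\geq
2^{-N-1}$ there. It follows that
\begin{equation}\label{czero}
h'-Ct\leq h_t\leq\chi+Ct,\qquad
\ep\,\omega_0^N\leq\tilde\omega^N\leq C\omega_Y^N.
\end{equation}
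Taking $h'=\min\chi$ shows that the $h_t$ are uniformly bounded.

Both $\omega_0$ and $\omega_Y$ are pullbacks of Fubini--Study forms.
So the density of $\omega_t^N$ is locally a sum of terms
$t^je^{\varphi}|f|^2$, with $\varphi$ smooth and $f$ holomorphic, both
independent of $t$. Hence $\ric(\omega_t)\leq C\omega_Y$, and by
convexity of $y\mapsto\log(\ep+e^y)$,
\[
-\ric(\tilde\omega)\geq c_t\,(\tilde\omega-\omega_t-dd^c\chi)-C\omega_Y
\]
for some function $c_t>0$. Let $S=\tr_{\omega_Y}\tilde\omega$, and let
$C_1\geq1$ be a bound for $\tr_{\omega_Y}(\omega_t+dd^c\chi)$. Where
$S\geq C_1$ the Aubin--Yau inequality gives
\[
\Delta_{\tilde\omega}\log S\geq
-\frac{\tr_{\omega_Y}\ric(\tilde\omega)}{S}-B_0\tr_{\tilde\omega}\omega_Y
\geq -C-B_0\tr_{\tilde\omega}\omega_Y,
\]
with $B_0$ depending only on the curvature of $\omega_Y$.

By the construction of $Y$ there is a function $\psi_0\leq0$, smooth
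on $\Xr$ and with logarithmic poles along $Y\setminus\Xr$, such that
$\omega_0+dd^c\psi_0\geq\delta\omega_Y$ for some $\delta>0$. Put
$B_1=(B_0+1)/\delta$. The function $\log S+B_1(\psi_0-h_t)$ attains
its maximum on $\Xr$. At that point either $S\leq C_1$ or
$\tr_{\tilde\omega}\omega_Y\leq C$, and in the second case $S\leq C$
by (\ref{czero}). Therefore
\begin{equation}\label{ctwo}
\tilde\omega\leq Ce^{-B_1\psi_0}\omega_Y
\end{equation}
on $\Xr$, uniformly in $t$.

Along a sequence $t\to0$ the $h_t$ now converge in
$C^1_{\mathrm{loc}}(\Xr)$. The limit extends to a bounded
$\omega_0$-plurisubharmonic function $h$ on $Y$ which satisfies (1).
By (\ref{czero}) and (\ref{ctwo}), $\omega$ is locally bounded above
and below by K\"ahler forms on $\Xr$. On the open set
$\Omega=\{h<\chi\}\cap\Xr$ we have
\begin{equation}\label{MA}
\omega^N=\ep\,\omega_0^N.
\end{equation}
A solution of this equation with bounded Laplacian is $C^{2,\alpha}$
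by \cite{wang}, so $h$ is smooth on $\Omega$. Finally $\pi$ is a
rational bivector on $Y$ which is regular on $\Xr$, so (\ref{ctwo})
gives
\begin{equation}\label{crude}
\log|\pi|^2_\omega\leq C+\kappa(\rho-\psi),
\end{equation}
where $\kappa>0$ is independent of $\chi$ and $\ep$.

\subsection{The contact set}\label{contact} From now on we assume the
hypotheses of (2). Then $Z=\{h=\chi\}$ is a compact subset of $B$. The
next lemma adapts Caffarelli's estimate for second derivatives near a
free boundary, \cite{caf}.

\begin{lem}
We have $\limsup\tr_\theta\omega\leq N$ as one approaches $Z$ from
$\Omega$.
\end{lem}
\begin{proof}
Let $U=\tr_\theta\omega$ and $w=\chi-h\geq0$, so that $\Delta_\theta
w=N-U$ is bounded on $B$. Differentiating (\ref{MA}) twice and using
the concavity of $\log\det$ gives $\Delta_\omega U\geq-C$ on
$\Omega$ near $Z$.

Suppose that the upper limit is $\Lambda>N$. Choose $p_j\in\Omega$, at
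distance $d_j\to0$ from $Z$, with $U(p_j)\to\Lambda$, and put
\[
w_j(y)=d_j^{-2}w(p_j+d_jy),\qquad U_j(y)=U(p_j+d_jy).
\]
On $\{|y|<4\}$ the $w_j$ are nonnegative with uniformly bounded
Laplacian, and each vanishes somewhere on the unit sphere. By
Harnack's inequality and interior estimates a subsequence converges in
$C^1(\{|y|\leq2\})$ to a function $w_\infty\geq0$ which vanishes at a
point $y_0$ of the unit sphere.

Choose $\Lambda_j\to\Lambda$ such that $\Lambda_j-U_j\geq 0$ on the
open unit ball. These functions are supersolutions of uniformly
elliptic equations with right-hand sides $O(d_j^2)$, and they tend to
zero at the origin. By the weak Harnack inequality, \cite[Theorem
9.22]{gt}, they tend to zero in measure on compact subsets. So
$\Delta_\theta w_\infty=N-\Lambda<0$ on the unit ball, and the minimum
principle gives $w_\infty\geq c(1-|y|^2)$ there, with $c>0$. This is
impossible since $w_\infty$ and its gradient vanish at $y_0$.
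\end{proof}

\subsection{The maximum principle}\label{bochner} To finish we use a
Bochner argument. As in the Bochner principle of \cite{ggk}, the
singularities make no contribution because of (\ref{null}).

\begin{proof}[Proof of Proposition \ref{envprop}]
By (\ref{MA}), $\ric(\omega)=\ric(\omega_0)$ on $\Omega$. Curvature
decreases on submanifolds, so $\ric(\omega_0)\leq(N+1)\omega_0$. Since
$\pi$ is holomorphic and nowhere zero, the Bochner formula gives
\[
\Delta_\omega\log|\pi|^2_\omega\geq-(a-1)\tr_\omega\omega_0,
\]
where $a>1$ depends only on $N$. Let $b=\kappa+a+1$, choose $\ep$ so
that $N\ep^{-1/N}\geq bN+1$, and put
\[
Q=\log|\pi|^2_\omega+a\rho-b(\rho+h).
\]
By (\ref{MA}), the inequality of arithmetic and geometric means, and
(\ref{crude}),
\[
\Delta_\omega Q\geq\tr_\omega\omega_0-bN\geq1,\qquad
Q\leq C-\rho-\kappa\psi\quad\text{on }\Omega.
\]
Let $M>\log\sup_B(N^2e^{b\rho}|\pi|^2_\theta)$. By Lemma
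\ref{contact}, $Q<M$ at all points of $\Omega$ near $Z$. We claim that
$Q\leq M$ on the whole of $\Omega$.

For large $\tau$ let $\psi_\tau$ be a regularised maximum of $\psi$
and $-\tau$, equal to $\psi$ where $\psi>1-\tau$. Then
$\Theta_\tau=k\omega_0+dd^c\psi_\tau$ is smooth and semipositive on
$Y$. The function $Q_\tau=Q+(\kappa+1)(\psi-\psi_\tau)$ satisfies
$Q_\tau\leq Q$ and $Q_\tau\leq C_\tau+\psi-\rho$. So $\{Q_\tau\geq
M\}$ is a compact subset of $\Omega$. Let $\Gamma$ be a smooth convex
function which vanishes on $(-\infty,M]$ and has $0<\Gamma'\leq1$ on
$(M,\infty)$. By Stokes' theorem $\int_\Omega
dd^c\Gamma(Q_\tau)\wedge\omega^{N-1}=0$. The form
$dd^c(\psi-\psi_\tau)=\Theta-\Theta_\tau$ is at least $-\Theta_\tau$
and vanishes where $\psi>1-\tau$. Therefore
\[
\frac{1}{N(\kappa+1)}\int_\Omega\Gamma'(Q_\tau)\,\omega^N
\leq\int_{\{\psi\leq1-\tau\}}\Theta_\tau\wedge\omega^{N-1}
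=kL^N-\int_{\{\psi>1-\tau\}}\Theta\wedge\omega^{N-1}.
\]
Here $\omega^{N-1}$ is the Bedford--Taylor product on $Y$, \cite{bt}.
As $h$ is bounded, this has class $L^{N-1}$ and puts no mass on $D$.
So as $\tau\to\infty$ the right-hand side tends to $D\cdot
L^{N-1}=0$. By Fatou's lemma $\Gamma'(Q)=0$ on $\Omega$, which proves
the claim.

This gives (2) on $\Omega$. On $Z$ we have $\omega=\theta$ almost
everywhere, because $h$ has locally integrable second derivatives, so
(2) holds there too.
\end{proof}

\section{Comparison of pole orders}\label{comparison}

\subsection{}\label{compare} This section is devoted to the following
inequality.

\begin{thm}
Let $v=\ord_F$ and $v'$ belong to $\val$, with $v\leq v'$. Then for
every $m\geq1$
\[
\lambda(v')-\lambda(v)\leq A(v')-m\lct(\fa_m(v)).
\]
\end{thm}

We fix $v$, $v'$ and $m$. Let $r>0$ be a small parameter and put
$s=\log(1/r)$. In this section all constants are independent of $r$.

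\subsection{Balls attached to a valuation}\label{balls} Let
$w=c\cdot\ord_{F'}\in\val$. Take a smooth model over $Y$ which
contains $F'$, and small coordinates $z_1,\dots,z_N$ around a general
point of $F'=\{z_1=0\}$, scaled so that the chart contains the
polydisc of radius $3$. Put
\[
y=(r^{-c}z_1-2,\,z_2,\dots,z_N),\qquad B_r(w)=\{|y|<1\}.
\]
This is a coordinate ball in $\Xr$ which shrinks to $o$ as $r\to0$. In
the coordinates $y$ the following hold uniformly on the ball.
\begin{enumerate}
\item For $0\neq f\in R$ we have $r^{-w(f)}f=\bar f(y)+O(r^c)$, where
$\bar f$ is the leading term of $f$ along $F'$.
\item The bivector $r^{\lambda(w)}\pi$ has a nonzero limit, and
$r^{-A(w)}\sigma^n$ has a nowhere vanishing limit.
\item The density of $\omega_Y^N$, the function $|g|$ and the norm of
any section of a line bundle on $Y$ which is nonzero and fixed in
advance are bounded below by powers of $r$.
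\end{enumerate}

\subsection{The potential}\label{potential} Use the coordinates $y$ on
$B_r(v)$. Choose $\chi$, constant outside $B_r(v)$, such that
$\rho+\chi=s^2|y|^2$ on $B=\{|y|<\frac12\}$ and $\chi\geq s^2/5$ on
$Y\setminus B$. Let $h$ be given by Proposition \ref{envprop} and put
$u=\rho+h$. This is plurisubharmonic on $\Xr$ and
\begin{equation}\label{small}
u\leq1\quad\text{on }\{|y|\leq1/s\}.
\end{equation}
There are $\beta>0$ and $C$ such that $\int_Ye^{\beta(\sup
h-h)}\omega_Y^N\leq C$ for all $\omega_0$-plurisubharmonic functions,
\cite{tian}. The set in (\ref{small}) has volume at least a power of
$r$, so $\sup h\leq Cs$. Thus, for small $r$, $h\leq\chi-1$ outside
$\{|y|\leq\frac14\}$. Proposition \ref{envprop} (2) now gives
\begin{equation}\label{upper}
|\pi|^2_{dd^cu}\leq Cs^4r^{-2\lambda(v)}e^{bu}
\end{equation}
almost everywhere on $\Xr$.

Next choose polynomials $P=(P_1,P_2,\dots)$ generating $\fa_m(v)$, of
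degree at most $k'$, where $k'\geq m$, and include all the $x_i^{k'}$
among them. The function
\[
h'=\frac1{2k'}\log(1+r^{-2m}|P|^2)-\frac\rho2-C
\]
is smooth on $Y$ and $\omega_0+dd^ch'\geq\frac12\omega_0$. For large
$C$ it is at most $-\rho$ on $B$, and it is $O(s)$ on $Y$. So
$h'\leq\chi$, and Proposition \ref{envprop} (1) gives
\begin{equation}\label{lower}
u\geq\frac\rho2+\frac1{2k'}\log(1+r^{-2m}|P|^2)-C.
\end{equation}

\subsection{}\label{hull} The hypothesis $v\leq v'$ enters through the
next lemma, whose proof is by Demailly's method of approximation.

\begin{lem}
We have $\limsup_{r\to0}\,s^{-1}\sup_{B_r(v')}u\leq0$.
\end{lem}
\begin{proof}
We use a standard consequence of the Ohsawa--Takegoshi theorem, see
\cite[\S 1]{del}. There exist a Hermitian line bundle $L_0$ on $Y$ and
a constant $C$ such that, for every bounded
$\omega_0$-plurisubharmonic $h$, every $j\geq1$ and every $p\in Y$,
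some section $e$ of $jL+L_0$ satisfies
\[
|e(p)|^2=e^{jh(p)},\qquad \int_Y|e|^2e^{-jh}\omega_Y^N\leq C.
\]
Since $L$ is big we can fix a nonzero section of $j_0L-L_0$ for some
$j_0$. Take $p\in B_r(v')$ and multiply $e$ by this section. The
result is an element $f$ of $H^0(Y,(j+j_0)L)$, which is a finite
dimensional subspace of $R$. By \ref{balls} (3) and (\ref{small}),
\[
|f(p)|^2\geq r^{C}e^{ju(p)},\qquad
\int_{\{|y|\leq1/s\}}|f|^2\,dy\leq e^jr^{-C},
\]
where the integral is taken in $B_r(v)$ and $C$ does not depend on
$j$.

Choose a basis $f_i$ of this subspace which is compatible with the
filtration by $v$, and write $f=\sum c_if_i$. The leading terms $\bar
f_i$ along $F$ are linearly independent holomorphic functions of $y$,
so their jets of some finite order at the origin are independent. By
\ref{balls} (1) the integral above is therefore at least
$s^{-C_j}\max_i|c_i|^2r^{2v(f_i)}$ for small $r$. On the other hand
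\[
|f(p)|\leq C_j\max_i|c_i|r^{v'(f_i)}\leq C_j\max_i|c_i|r^{v(f_i)}.
\]
Hence $ju(p)\leq2Cs+O(\log s)$ for each fixed $j$, uniformly in $p$.
The lemma follows on letting $r\to0$ and then $j\to\infty$.
\end{proof}

\subsection{} Let $T=\sigma^{n-1}\wedge\bar\sigma^{n-1}$ and
$dV=\sigma^n\wedge\bar\sigma^n$. The form $T$ is closed and positive.
The form $df\wedge df'\wedge\sigma^{n-1}$ is a fixed multiple of
$\{f,f'\}\sigma^n$, so for every semipositive $(1,1)$-form $\omega$,
\begin{equation}\label{identity}
\omega^2\wedge T=c_n|\pi|^2_\omega\,dV,
\end{equation}
where $c_n>0$ depends only on $n$.

\begin{proof}[Proof of Theorem \ref{compare}]
Choose $e_1,\dots,e_N\in R$ whose leading terms along $v'$ are
algebraically independent. For a small fixed $\eta>0$ put
\[
\varphi=\eta\Big(C_0s+\log|g|^2
+\log\big(1+\textstyle\sum_i|r^{-v'(e_i)}e_i|^2\big)\Big),
\]
where $C_0$ is chosen so that $\varphi\geq\eta s$ on $B_r(v')$. This
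is a smooth plurisubharmonic function on $\Xr$ which tends to
$-\infty$ at the singular locus, and $\varphi\leq C\eta(s+\rho)$. Here
and below the constants multiplying $\eta$ are independent of $\eta$.

Let $W=\{u<\varphi\}$. By Lemma \ref{hull}, $W$ contains $B_r(v')$
when $r$ is small. If $\eta$ is small then (\ref{lower}) shows that
$|P|^2\leq r^{2m-C\eta}$ on $W$. So $W$ lies in a small neighbourhood
of $o$, and $u\leq C\eta s$ on $W$. Since $u$ is bounded below, $W$ is
relatively compact in $\Xr$. The comparison principle of \cite{bt},
whose proof needs only that $T$ is closed and positive, gives
\[
\int_W(dd^c\varphi)^2\wedge T\leq\int_W(dd^cu)^2\wedge T.
\]

We estimate both sides using (\ref{identity}). The map $(\bar
e_1,\dots,\bar e_N)$ is generically an immersion. So, by \ref{balls},
the integral of $(dd^c\varphi)^2\wedge T$ over $B_r(v')$ is at least
$c\,\eta^2r^{2A(v')-2\lambda(v')}$ for some $c>0$. Let
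$0<t<\lct(\fa_m(v))$. Then $|P|^{-2t}dV$ is integrable near $o$, so
$\int_WdV\leq C_tr^{t(2m-C\eta)}$. With (\ref{upper}) this yields
\[
c\,\eta^2r^{2A(v')-2\lambda(v')}\leq
C_t\,s^4\,r^{-2\lambda(v)-C\eta+t(2m-C\eta)}.
\]
Letting $r\to0$ and then $\eta\to0$ we obtain
$A(v')-\lambda(v')\geq mt-\lambda(v)$. Now let $t$ tend to
$\lct(\fa_m(v))$.
\end{proof}

\section{Symplectic Koll\'ar components}\label{kollar}

\subsection{}\label{dominate} Theorem \ref{compare} allows us to
replace any valuation by a Koll\'ar component at an arbitrarily small
cost.

\begin{prop}
Let $v\in\val$ and $\delta>0$. There is a Koll\'ar component $v'\geq
v$ with $\lambda(v')\leq\lambda(v)+\delta$. If $v$ computes the log
canonical threshold of an $\m$-primary ideal then one can take
$\delta=0$.
\end{prop}
\begin{proof}
We may assume that $v=\ord_F$; write $\fa_m=\fa_m(v)$. By \ref{facts}
(1) there is a Koll\'ar component $v_m$ with $v_m(\fa_m)=m$ and
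$A(v_m)=m\lct(\fa_m)\leq A(v)$. Let $g_0$ and $e$ be as in
\ref{facts} (4). Then $v_m(g_0)\leq C$, where $C=A(v)/\lct(g_0)$. If
$v(f)=j>0$ then $g_0^jf^{m+e}\in\fa_m^j$, so that $(m+e)v_m(f)\geq
j(m-C)$. Thus for $m>C$ the valuation $v'=\frac{m+e}{m-C}v_m$
satisfies $v'\geq v$. By Theorem \ref{compare},
\[
\lambda(v')-\lambda(v)\leq A(v')-A(v_m)\leq\frac{e+C}{m-C}A(v),
\]
which tends to zero as $m\to\infty$.

In the second case \ref{facts} (3) provides an $m$ such that
$\fa_{mj}=\fa_m^j$ for all $j$. Then $v_m\geq v$, and we take
$v'=v_m$.
\end{proof}

\subsection{}\label{maximum} Let $\fb$ and $\gamma$ be as in Theorem
\ref{local}. By Proposition \ref{dominate} there is a Koll\'ar
component $v_0$ with $v_0(\fb)>\gamma\lambda(v_0)$. For $\mu>0$ define
a function on $\val$ by
\[
\Psi(v)=\frac{A(v)+\mu\,v(\fb)}{\lambda(v)}.
\]
It is invariant under scaling. We fix $\mu$ so large that
$\Psi(v_0)>n+\mu\gamma$. By (\ref{Alambda}),
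\begin{equation}\label{keep}
\Psi(v)\geq\Psi(v_0)\quad\text{implies}\quad v(\fb)>\gamma\lambda(v).
\end{equation}
The proof of the next lemma follows the method of \cite[Section
3]{xu}.

\begin{lem}
The function $\Psi$ attains a maximum on the set of Koll\'ar
components.
\end{lem}
\begin{proof}
Let $q$ be as in \ref{facts} (2). The ideal $\fb$ contains a power of
$\m$. So by (\ref{Alambda}) and (\ref{keep}) there is an integer $k$
such that $v(\m^k)\geq qA(v)$ whenever $\Psi(v)\geq\Psi(v_0)$. For
$f\in\m$ let $\fc_f=(f)+\m^k$. Let $\mathcal P$ be the set of
$v\in\val$ such that, for some $f$, we have $\lct(\fc_f)=1/q$ and
$v(\fc_f)=qA(v)$. By \ref{facts} (2), $\mathcal P$ contains every
Koll\'ar component with $\Psi(v)\geq\Psi(v_0)$.

For a given $f$, the valuations in question are the rational points of
finitely many simplicial cones of monomial valuations on a log
resolution of $\fc_f$. On each cone $A$ is linear. The functions
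$v(\fb)$ and $\lambda(v)$ are piecewise linear with rational
coefficients: by (\ref{monomial}) they are determined by the Newton
polyhedra of the generators of $\fb$ and of the coefficients of $\pi$.
Now $\fc_f$ depends only on the class of $f$ in the finite dimensional
space $\m/\m^k$. Over a dense open subset of any irreducible
subvariety of this space, and after a finite \'etale base change,
there is a simultaneous log resolution for which the cones, the log
discrepancies and the Newton polyhedra are constant. By Noetherian
induction only finitely many such collections of data occur.

Subdivide the cones so that $v(\fb)$ and $\lambda$ are linear on each.
On each piece $\Psi$ is a ratio of linear functions with positive
denominator, so it is maximal on an extremal ray. Hence $\Psi$ attains
its maximum on $\mathcal P$, say at $v$, corresponding to $f$.
Proposition \ref{dominate} gives a Koll\'ar component $v'\geq v$ with
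$\lambda(v')\leq\lambda(v)$. Since $qA(v')\geq v'(\fc_f)\geq
v(\fc_f)=qA(v)$, we have $\Psi(v')\geq\Psi(v)$. So $v'$ is the
required maximiser.
\end{proof}

\subsection{Moving towards a leaf}\label{leaf} The leaves which occur
in the next proof need not be algebraic. We produce a function
vanishing to high order along one of them by counting dimensions, as
is done in algebraicity criteria for foliations, \cite{bost}.

\begin{lem}
Let $v=\ord_E$ be a Koll\'ar component which is not symplectic, and
let $J$ be a positive integer. Then there exist $\delta>0$, $0\neq
f\in\m$ and $w\in\val$ such that
\[
w\geq v,\qquad \lambda(w)\leq\lambda(v)+2\delta,\qquad
w(f)\geq(1+J\delta)v(f).
\]
\end{lem}
\begin{proof}
Write $\lambda=\lambda(v)$ and take coordinates as in \ref{pole}. Let
$\pi_0$ be the leading term of $\pi$. It is a Poisson bivector on
$\{z_1\neq0\}$, homogeneous of degree $-\lambda$ in $z_1$. By
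hypothesis its symplectic leaves have dimension at most $N-2$. The
distribution spanned by $z_1\partial_1$ and the tangent spaces to
these leaves is involutive, is invariant under scaling of $z_1$, and
has rank at most $N-1$. By the theorem of Frobenius, near a general
point $p$ of $E$ it has a first integral which is independent of $z_1$
and has nonzero differential. We may therefore choose analytic
coordinates centred at $p$ in which $z_2$ is a Casimir function for
$\pi_0$. The coefficients of $\pi$ in the frame
$z_1\partial_1,\partial_2,\dots,\partial_N$ then lie in
$z_1^{-\lambda}\mathcal O_p$, and those involving $\partial_2$ lie in
$z_1^{1-\lambda}\mathcal O_p$.

For large divisible $k$ the space $\fa_k(v)/\fa_{k+1}(v)$ has
dimension at least $ck^{N-1}$, with $c>0$. It embeds in the ring of
power series in $z_2,\dots,z_N$ by $f\mapsto(z_1^{-k}f)|_{z_1=0}$. The
ideal $(z_2)+(z_3,\dots,z_N)^{Jk}$ has codimension at most
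$(Jk)^{N-2}$. So for some $k$ there is an $f$ with $v(f)=k$ whose
image lies in this ideal.

Let $\delta=1/Jk$, and let $w$ be the monomial valuation at $p$ with
\[
w(z_1)=w(z_2)=1,\qquad w(z_i)=\delta\quad(i\geq3).
\]
It is unchanged if the $z_i$ are replaced by algebraic coordinates
which agree with them to high order, so $w\in\val$. Clearly $w\geq v$
and $w(f)\geq k+1=(1+J\delta)k$. In the frame
$z_1\partial_1,\dots,z_N\partial_N$ a coefficient of $\pi$ has value
at least $-\lambda-2\delta$ if it does not involve $z_2\partial_2$,
and at least $(1-\lambda)-1-\delta$ if it does. By (\ref{monomial}),
$\lambda(w)\leq\lambda+2\delta$.
\end{proof}

\subsection{} We can now prove the local theorem.

\begin{proof}[Proof of Theorem \ref{local}]
Let $v=\ord_E$ be the maximiser given by Lemma \ref{maximum}. By
(\ref{keep}) we have $v(\fb)>\gamma\lambda(v)$. Suppose that $v$ is
not symplectic. Take $\alpha$ from Lemma \ref{alpha}, choose $J$ with
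$\alpha J>3\Psi(v)$, and let $\delta$, $f$ and $w$ be as in Lemma
\ref{leaf}. By Proposition \ref{dominate} there is a Koll\'ar
component $v'\geq w$ with $\lambda(v')\leq\lambda(v)+3\delta$. Lemma
\ref{alpha} gives $A(v')\geq A(v)+\alpha J\delta$. Hence
\[
\Psi(v')\geq\frac{A(v)+\mu\,v(\fb)+\alpha J\delta}{\lambda(v)+3\delta}
>\Psi(v),
\]
a contradiction.
\end{proof}

\section{Nilpotent Hamiltonians}\label{nilpotent}

\subsection{}\label{nilval} From now on $X$ is conical, as in
\ref{main}, and $o$ is its vertex. We denote the Euler vector field by
$\eu$.

\begin{lem}
If $H\in R_d$ is generically nilpotent then
$v(H)>\frac{d}{\ell}\lambda(v)$ for some $v\in\val$.
\end{lem}
\begin{proof}
Let $\xi=\{H,-\}$. This derivation is nonzero on $K$, and therefore on
the graded Poisson algebra $\nil(H)$. Choose a homogeneous $f$ with
$\xi f\neq0$ and $\xi^2f=0$, and put $\tau=f/\xi f$. Let $K_H$ be the
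fraction field of the kernel of $\xi$ on $R$. Since $\xi\tau=1$, the
fraction field of $\nil(H)$ is the purely transcendental extension
$K_H(\tau)$, on which $\xi=\partial/\partial\tau$. By the Jacobi
identity $K_H$ is a Poisson subfield and $\{\tau,K_H\}\subseteq K_H$.
The element $H$ is Poisson central in $K_H$.

Let $D$ be a component of the divisor $\{H=0\}$ and let $w_0$ be the
restriction of $\ord_D$ to $K_H$. It is nontrivial, since
$e=w_0(H)>0$, so it is divisorial by Abhyankar's inequality. For $a\in
K_H^\times$ the function $\tilde a=a^eH^{-w_0(a)}$ is a unit at the
generic point of $D$. Hence
\[
e^2\frac{\{a,a'\}}{aa'}=\frac{\{\tilde a,\tilde a'\}}{\tilde a\tilde a'}
\]
is regular there, that is, $w_0(\{a,a'\})\geq w_0(a)+w_0(a')$. The
derivation $\{\tau,-\}$ of $K_H$ has a pole of finite order along
$w_0$, so there is an integer $M$ with $w_0(\{\tau,a\})\geq w_0(a)-M$
for all $a$. Define a divisorial valuation of $K_H(\tau)$ by
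\[
w\Big(\sum a_i\tau^i\Big)=\min_i\,(w_0(a_i)-iM).
\]
The product rule gives $\lambda(w)\leq0$. Extend $w$ to the finite
extension $K$. By \ref{pole} we still have $\lambda(w)\leq0$.

The group $\C^\times$ preserves $K_H$ and $w_0$, and rescales $\tau$.
So it fixes $w$ on $K_H(\tau)$. Having no nontrivial finite quotient,
it also fixes each of the finitely many extensions to $K$. Thus
$w(\sum f_i)=\min w(f_i)$ for $f_i\in R_i$. For a large integer $j$
put
\[
v\Big(\sum f_i\Big)=\min_i\,(w(f_i)+ij).
\]
This is a valuation centred at $o$. It is a Gauss extension, with
rational values, of the restriction of $w$ to $K^{\C^\times}$, and so
it is divisorial. Finally $\lambda(v)\leq j\ell$ and $v(H)=e+jd$.
\end{proof}

\subsection{}\label{euler} The degeneration defined by a symplectic
Koll\'ar component is known to be formally trivial, \cite{no},
\cite{xz}. We need the following version of this, which has a short
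direct proof.

\begin{prop}
Let $v=\ord_E$ be a symplectic Koll\'ar component, and write
$\lambda=\lambda(v)$ and $\fa_j=\fa_j(v)$. There exists $f\in R$ such
that the derivation
\[
\zeta=\tfrac1\ell\,\eu+\{f,-\}
\]
preserves every $\fa_j$ and acts on $\fa_j/\fa_{j+1}$ by the scalar
$j/\lambda$.
\end{prop}
\begin{proof}
Let $\mathcal X=\spec\bigoplus_{j\in\Z}\fa_jt^{-j}$. It is flat over
the $t$-line, its general fibre is $X$, and its central fibre is the
normal cone $X_0=\spec\bigoplus_j\fa_j/\fa_{j+1}$. Let $\eu_0$ be the
Euler field of $X_0$ and let $\mathcal U\subseteq\mathcal X$ be the
locus where the projection to the line is smooth. In the notation of
\ref{pole}, $z_1/t,z_2,\dots,z_N$ are relative coordinates at a
general point of $X_0$. Consequently, if a tensor $\beta$ on $\Xr$ has
order $k$ along $E$ in the logarithmic frame, then $t^{-k}\beta$ is a
regular relative tensor on $\mathcal U$. Its restriction $\bar\beta$
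to the smooth locus of $X_0$ is nonzero and has weight $k$.

The bivector $t^\lambda\pi$ is nondegenerate away from $X_0$ and,
since $v$ is symplectic, at the generic point of $X_0$. So it is
nondegenerate on $\mathcal U$. Thus $\sigma$ has order $\lambda$ and
$\bar\sigma$ is symplectic.

Consider the forms $\beta=\frac1\ell\iota_{\eu}\sigma+df$ with $f\in
R$. They satisfy $d\beta=\sigma$, so the order $k$ of any of them is
at most $\lambda$. Moreover $k>0$. Indeed $\beta$ is regular on a
resolution of $X$ by \cite{gkkp}, and its pullback to a smooth
projective model of $E$ vanishes because $E$ is rationally connected,
\cite{zhang}. Choose $\beta$ with $k$ maximal.

By Cartan's formula and normality, a closed $1$-form of weight $k>0$
on the smooth locus of $X_0$ is the differential of an element of
$\fa_k/\fa_{k+1}$. If $k<\lambda$ then $\bar\beta$ is closed, and
subtracting from $\beta$ the differential of a lift of this element
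increases $k$. So $k=\lambda$. Now
$\bar\beta-\frac1\lambda\iota_{\eu_0}\bar\sigma$ is closed, and by the
same device we may assume that it is zero.

Define $\zeta$ by $\iota_\zeta\sigma=\beta$. After changing the sign
of $f$ if necessary, it has the required form. It is the contraction
of $t^\lambda\pi$ with $t^{-\lambda}\beta$, so it is regular on
$\mathcal U$, and it restricts to $\frac1\lambda\eu_0$ on $X_0$. The
proposition follows by applying $\zeta$ to $t^{-j}a$ for $a\in\fa_j$.
\end{proof}

\subsection{} We combine these two results with Theorem \ref{local}.

\begin{proof}[Proof of Theorem \ref{nilthm}]
Let $H\in R_d$ be generically nilpotent and take $v$ from Lemma
\ref{nilval}. For large $k$ the ideal $\fb=(H)+\m^k$ has
$v(\fb)=v(H)$. By Theorem \ref{local} with $\gamma=d/\ell$ we may
therefore assume that $v=\ord_E$ is a symplectic Koll\'ar component.
Let $\zeta$ and $f$ be as in Proposition \ref{euler}. Since
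$\fa_1=\m$, the derivation $\{f,-\}$ preserves $\m$. Let
$M=R/\m^{d+1}$ and let $M'$ be the image of $\fa_{v(H)}$ in $M$. This
is a $\zeta$-stable subspace containing the nonzero class of $H$. As
$\fa_j\subseteq\m^{d+1}$ for large $j$, the eigenvalues of $\zeta$ on
$M'$ are among the numbers $j/\lambda$ with $j\geq v(H)$. Thus
\begin{equation}\label{eigen}
\text{every eigenvalue of $\zeta$ on $M'$ is real and greater than }
d/\ell.
\end{equation}

(1) Suppose that $R_\ell=0$. Let $\g$ be the Lie algebra of
Hamiltonian derivations which preserve $\m$. It is graded and has no
component of degree zero. Its homogeneous elements act nilpotently on
$M$ and are closed under commutators. By Jacobson's form of Engel's
theorem, \cite[Chapter II, \S 2]{jac}, the graded subspaces $\g^iM$
decrease to zero. Choose $i$ such that the class of $H$ lies in
$\g^iM$ but not in $\g^{i+1}M$. On $\g^iM/\g^{i+1}M$ the operator
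$\zeta$ acts as $\frac1\ell\eu$. So $d/\ell$ is an eigenvalue of
$\zeta$ on a quotient of $M'\cap\g^iM$, contradicting (\ref{eigen}).

Now suppose that $G(X)$ is infinite. Then it contains the additive
group or $\C^\times$, and we need only consider the second case.
Choose generators of $R$ which are homogeneous both for the degree and
for the weight of this $\C^\times$. Let $H$ be one for which the ratio
$c$ of weight to degree is largest; inverting the action if necessary,
we have $c>0$. Each application of $\{H,-\}$ adds $c\deg H$ to the
weight and $\deg H-\ell$ to the degree. No nonzero element has weight
greater than $c$ times its degree, so $\{H,-\}$ is locally nilpotent.

(2) Here $\ell=2$, and $f$ has no linear term because $\{f,-\}$
preserves $\m$. So $\zeta$ acts on $\m^d/\m^{d+1}=R_d$ as
$\frac d2+\{f_2,-\}$, where $f_2$ is the quadratic part of $f$. By
(\ref{eigen}), $H$ is a sum of generalised eigenvectors of
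$\{f_2,-\}$ with positive eigenvalues. The operators
$\exp(-t\{f_2,-\})$ come from $\Sp(V)$, and they take $H$ to zero as
$t\to+\infty$.
\end{proof}

\section{Endomorphisms}\label{endo}

\subsection{}\label{ratio} Let $\A$ and $\A'$ be two filtered
quantisations, or two filtered Poisson deformations, of $R$. In both
cases we write $[-,-]$ for the bracket, $\deg$ for the filtration
degree and $\gr a\in R$ for the symbol of an element $a$.

\begin{lem}
Let $\phi:\A\to\A'$ be an injective homomorphism. If
$\phi(\A_i)\not\subseteq\A'_i$ for some $i$ then $R$ has a generically
nilpotent element.
\end{lem}
\begin{proof}
Lift a finite set of homogeneous generators of $R$ to $\A$. Let $a$ be
one of these lifts for which $c=\deg\phi(a)/\deg a$ is largest. Then
$\deg\phi(a')\leq c\deg a'$ for all $a'\in\A$, and so $c>1$. Let
$H=\gr\phi(a)$, of degree $d=c\deg a$. For $0\neq a'\in\A$,
\[
\deg\,[\phi(a),-]^j\phi(a')\leq c\,(\deg a'+j(\deg a-\ell))
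=c\deg a'+j(d-c\ell).
\]
For large $j$ this is less than $\deg\phi(a')+j(d-\ell)$, which means
that $\{H,-\}^j$ kills $\gr\phi(a')$. So $\nil(H)$ contains the graded
algebra $S=\gr\phi(\A)$.

Let $t$ be the transcendence degree of $S$. Choose a finitely
generated subalgebra $S'\subseteq S$ with the same fraction field, and
a closed subvariety $Z\subseteq X$ of dimension $t$ which dominates
$\spec S'$. Every nonzero element of $S$ divides a nonzero element of
$S'$, so $S$ embeds in $\C[Z]$. Hence $\dim S_{\leq i}=O(i^t)$. But
$\phi$ is injective, so $\dim S_{\leq ci}\geq\dim\A_i$, which grows
like $i^N$. Therefore $t=N$ and $H$ is generically nilpotent.
\end{proof}

\subsection{} The main theorem follows.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\phi:\A\to\A'$ be injective. By Lemma \ref{ratio} and Theorem
\ref{nilthm} (1), $\phi(\A_i)\subseteq\A'_i$ for all $i$. These spaces
have the same finite dimension, so $\phi$ is an isomorphism of
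filtered algebras.

Taking $\A'=\A$ we obtain a homomorphism $\phi\mapsto\gr\phi$ from the
automorphism group of $\A$ to $G(X)$. Suppose that $\phi\neq1$ lies in
its kernel. Let $j\geq1$ be maximal such that $\phi-1$ maps each
$\A_i$ into $\A_{i-j}$. Then $\phi-1$ induces a nonzero Poisson
derivation of $R$ of degree $-j$. This derivation is locally
nilpotent, and it has a homogeneous Hamiltonian. This contradicts
Theorem \ref{nilthm} (1).
\end{proof}

\section{Examples}\label{examples}

\subsection{Symplectic reflection algebras}\label{quotients} Let $V$
be a symplectic vector space and $G<\Sp(V)$ a finite group. Then $V/G$
is a conical symplectic singularity with $\ell=2$, \cite{beau}, and
$R_2$ is the space of invariant quadratic forms. If $V$ is irreducible
then the symplectic form spans the space of invariant bilinear forms,
so $R_2=0$. This covers, for example, the wreath products
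$S_n\ltimes\Gamma^n$ with $\Gamma<\mathrm{SL}(2,\C)$ nonabelian.

The spherical symplectic reflection algebra $eH_{1,\mathbf c}e$ is a
filtered quantisation of $\C[V]^G$, and the centre of $H_{0,\mathbf
c}$ is a filtered Poisson deformation, \cite{eg}. So if $R_2=0$ then
both have the Dixmier property and a finite automorphism group, for
every value of $\mathbf c$. At $\mathbf c=0$ they are the invariants
of $G$ in the Weyl algebra and in $\C[V]$.

\begin{proof}[Proof of Corollary \ref{weyl}]
Let $\phi$ be an equivariant endomorphism. It is injective because the
Weyl algebra is simple and $\C[V]$ is Poisson simple. By Theorem
\ref{main} its restriction to the invariants preserves the filtration.
Let $x\neq0$ be a linear generator. Form the product, in some order,
of the elements $g(x)$ for $g\in G$, and let $a$ be its average over
$G$. This is an invariant of degree $|G|$. The symbol of $\phi(a)$ is
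$\prod_gg(\gr\phi(x))$, which has degree $|G|\deg\phi(x)$. Therefore
$\deg\phi(x)\leq1$. The constant term of $\phi(x)$ is an invariant
linear function of $x$, so it vanishes. Thus $\phi$ is linear and,
being injective, is an automorphism.
\end{proof}

\begin{rem}
If $G$ does have an invariant quadratic form then its centraliser in
$\Sp(V)$ is reductive of positive dimension, so it contains a copy of
$\C^\times$. The linear generators of positive weight span a
$G$-stable isotropic subspace. An invariant form of degree at least
three in these generators acts locally nilpotently, and its
exponential is a nonlinear equivariant automorphism. So the converse
of Corollary \ref{weyl} is also true.
\end{rem}

\subsection{Finite $W$-algebras} Let $e$ be a nilpotent element of a
semisimple Lie algebra. The intersection of the Slodowy slice at $e$
with the nilpotent cone is a conical symplectic singularity with
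$\ell=2$ for the Kazhdan grading. The central reductions of the finite
$W$-algebra of $e$ are filtered quantisations of it, \cite{premet}. If
$e$ is distinguished then its centraliser lies in positive degrees for
the grading defined by an $\mathfrak{sl}_2$-triple. So every
coordinate on the slice has degree greater than two, and Theorem
\ref{main} applies, in all types and at every central character.

\subsection{Quivers} Let $Q$ be a quiver whose underlying graph is a
tree, and let $\alpha$ be the dimension vector of a simple module for
its preprojective algebra. For a parameter $\nu$ with
$\nu\cdot\alpha=0$ let $\mathcal N(\nu,\alpha)$ be the variety of
semisimple modules of dimension $\alpha$ for the deformed
preprojective algebra. Then $\mathcal N(0,\alpha)$ is a conical
symplectic singularity with $\ell=2$, \cite{bs}. The moment map is
flat and its zero fibre is reduced and irreducible, \cite{cb}, so the
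coordinate ring of $\mathcal N(\nu,\alpha)$ is a filtered Poisson
deformation of that of $\mathcal N(0,\alpha)$.

By \cite{lp} the space $R_2$ is spanned by the functions $\tr(aa^*)$,
where $a$ runs over the arrows. The preprojective relations say that
the signed sum of these functions at each vertex is zero. On a tree
this forces them all to vanish, so Theorem \ref{main} applies. The
closure of the image of a Poisson map is a union of symplectic leaves,
and the leaves of $\mathcal N(\nu,\alpha)$ are the representation type
strata, \cite[Theorem 1.3]{martino}. In particular the simple modules
form a dense leaf. We conclude that a Poisson map from $\mathcal
N(\nu,\alpha)$ to itself whose image contains a simple module is an
automorphism, and that there are only finitely many such maps.

\end{document}
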